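\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\diag}{diag}

\title[Blow-up for conservation laws with a convex entropy]{Blow-up for conservation laws with a convex entropy in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a strictly convex entropy does not prevent finite-time blow-up of the amplitude or the total variation in strictly hyperbolic systems of conservation laws on the line. Our solutions start from smooth data and are smooth except at one point of space-time. The total variation can blow up even if the solution is bounded, the state space is convex and all fields are genuinely nonlinear. For every $p>2$ there is an example in which the $L^p$-norm blows up, so the bound given by the entropy is optimal. The method also produces gradient blow-up of a bounded solution to a totally linearly degenerate $3\times3$ system.
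\end{abstract}

\maketitle

\section{Introduction}
\label{sec: intro}

In 1965, Glimm~\cite{Glimm} obtained global weak solutions to strictly hyperbolic systems of conservation laws on the line for data of small total variation. His theorem and the subsequent well-posedness theory~\cite{BB} rest on a uniform bound for the total variation. For large data there is no such bound. Following the instability results in~\cite{JMR,Young}, Jenssen~\cite{Jenssen} found $3\times3$ systems with solutions whose amplitude or total variation becomes infinite in finite time. Baiti and Jenssen~\cite{BJ} obtained blow-up in amplitude with genuinely nonlinear fields, and Jenssen and Young~\cite{JY} obtained it for solutions that stay smooth until the blow-up time. These examples do not come with a strictly convex entropy, as the systems of continuum physics do. Whether such an entropy rules out blow-up has remained open; see the discussions in~\cite{BressanSurvey,BCZ}. The closest results known to us concern the $p$-system. They give blow-up of the total variation for approximate solutions~\cite{BCZ}, and for weak solutions that are admissible in the sense of Liu rather than through a convex entropy~\cite{Krupa}. We answer the question in the negative.

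We consider systems
\begin{align}
\label{eq: PDE}
  \partial_t u+\partial_x f(u)=0,
\end{align}
where $f\colon\Omega\to\R^N$ is smooth on an open set $\Omega\subset\R^N$. The flux $f$ is \emph{strictly hyperbolic} on a set if $Df$ has real eigenvalues $\lambda_1<\dots<\lambda_N$ there. It is \emph{uniformly hyperbolic} if, in addition, $Df$ is bounded and the gaps $\lambda_{i+1}-\lambda_i$ are bounded away from zero. Let $r_i$ be corresponding unit eigenvectors. A strictly hyperbolic flux is \emph{genuinely nonlinear} if $r_i\cdot\nabla\lambda_i\ne0$ for all $i$, and \emph{totally linearly degenerate} if $r_i\cdot\nabla\lambda_i=0$ for all $i$. When $f=\nabla h$ is a gradient, \eqref{eq: PDE} has the entropy pair
\begin{align*}
  \eta(u)=\tfrac12|u|^2,\qquad q(u)=u\cdot\nabla h(u)-h(u).
\end{align*}
By a \emph{punctured solution} on $[0,T]$, where $T>0$, we mean a smooth map
\begin{align*}
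  u\colon([0,T]\times\R)\setminus\{(T,0)\}\to\Omega
\end{align*}
that solves \eqref{eq: PDE} and equals a fixed state for large $|x|$. In particular, its initial data are smooth and it contains no shocks. Here is our main result.

\begin{thm}
\label{thm: amplitude}
There is $h\in C^\infty(\R^3)$ such that $f=\nabla h$ is strictly hyperbolic on all of $\R^3$ and \eqref{eq: PDE} has a punctured solution with compactly supported initial data and
\begin{align*}
  \TV(u(t,\cdot))\ge\|u(t,\cdot)\|_{L^\infty(\R)}\ge\log\frac1{T-t},\qquad 0\le t<T.
\end{align*}
Moreover, $f$ is uniformly hyperbolic on the convex hull of the range of $u$.
\end{thm}

The last assertion separates this example from concentration effects such as those in the Chaplygin gas, where the wave speeds coalesce. One might still hope for a bound on the variation of solutions that stay bounded, at least under genuine nonlinearity. This fails as well.

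\begin{thm}
\label{thm: variation}
There are $N\in\mathbb N$, $h\in C^\infty(\R^N)$ and a bounded, open, convex set $\Omega\subset\R^N$ with the following properties. The flux $f=\nabla h$ is strictly hyperbolic and genuinely nonlinear on $\Omega$, and \eqref{eq: PDE} has a punctured solution with values in a compact subset of $\Omega$ such that
\begin{align*}
  \lim_{t\nearrow T}\TV(u(t,\cdot))=\TV(u(T,\cdot))=\infty.
\end{align*}
\end{thm}

By the theorem of Dafermos and DiPerna~\cite[Ch.~5]{Dafermos}, a bounded weak solution that satisfies the entropy inequality for $\eta$ coincides with the classical solution for as long as the latter exists. Hence, the Cauchy problem in Theorem~\ref{thm: amplitude} has no bounded entropy solution on $[0,T]$, and the one in Theorem~\ref{thm: variation} has no entropy solution with uniformly bounded variation on $[0,T]$.

The entropy does control the $L^2$-distance of $u(t,\cdot)$ from its state at infinity. No larger exponent can be controlled.

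\begin{thm}
\label{thm: Lp}
For every $p\in(2,\infty)$ there are $h\in C^\infty(\R^3)$ and a punctured solution to \eqref{eq: PDE} with $f=\nabla h$ such that
\begin{align*}
  \lim_{t\nearrow T}\|u(t,\cdot)\|_{L^p(-1,1)}=\infty.
\end{align*}
The flux is uniformly hyperbolic and genuinely nonlinear on the range of $u$.
\end{thm}

Our construction also bears on a conjecture of Majda~\cite[p.~89]{Majda}. In its usual one-dimensional form, the conjecture says that a classical solution to a totally linearly degenerate system can break down only by leaving every compact subset of $\Omega$. Positive results are known for $2\times2$ systems in diagonal form~\cite{RS} and for data of small variation~\cite{Bressan88}. In general, the statement is false.

\begin{thm}
\label{thm: Majda}
There are a connected open set $\Omega\subset\R^3$ and a real-analytic flux $f\colon\Omega\to\R^3$ such that $Df$ has the constant eigenvalues $-1,0,1$ and \eqref{eq: PDE} has a punctured solution with values in a compact subset of $\Omega$ and
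\begin{align*}
  \lim_{t\nearrow T}\|\partial_xu(t,\cdot)\|_{L^\infty(\R)}=\lim_{t\nearrow T}\TV(u(t,\cdot))=\infty.
\end{align*}
\end{thm}

In this last example we claim neither an entropy nor convexity of $\Omega$. All our fluxes are built for the purpose, so the blow-up question for specific models such as the $p$-system remains open.

The strategy comes from the work of Auscher, Egert and Kosmala~\cite{AEK} on linear parabolic equations with complex coefficients. They make a self-similar ansatz and regard the coefficient as a control, which joins two elementary profiles across a compact interval. A projective variable turns this into a Riccati equation, and an obstruction over the reals disappears when the profile is allowed to be complex. For us, the coefficient is the matrix $Df(u)$. In Section~\ref{sec: log} we use it as a control to join two solutions of systems with constant coefficients, which gives Theorem~\ref{thm: amplitude}. In Section~\ref{sec: complex} the existence of an entropy takes the form of a controlled Riccati equation. It can be solved only by complex profiles, and exactly for the blow-up rates that the $L^2$-bound permits.

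The additional difficulty is that our coefficient has to be the Hessian of a function of the state and must have simple eigenvalues. We achieve this with tridiagonal matrices, and in Section~\ref{sec: convex} we add unknowns to make the state space convex. Reading off a nonlinearity from a prescribed singular solution is an established device for elliptic, parabolic and semilinear wave systems~\cite{SY,Mooney17,Tao}. Spiraling self-similar solutions appear in~\cite{Mooney}, and blow-up in amplitude driven by a focusing wave appears in~\cite{JY}.

\section{Self-similar solutions}
\label{sec: self-similar}

Equation \eqref{eq: PDE} is invariant under $(t,x)\mapsto(T-t,-x)$. We may therefore put the singularity at the initial time and work on
\begin{align*}
  H\coloneqq([0,\infty)\times\R)\setminus\{(0,0)\},
\end{align*}
with polar coordinates $x=\rho\cos\theta$, $t=\rho\sin\theta$, where $\rho>0$ and $\theta\in[0,\pi]$. All four theorems follow from the next proposition, whose proof occupies Sections~\ref{sec: log}--\ref{sec: convex}.

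\begin{prop}
\label{prop: main}
For each of the following items there are a connected open set $\Omega$, a strictly hyperbolic flux $f$ on $\Omega$, a smooth solution $v\colon H\to\Omega$ to \eqref{eq: PDE} and a constant $c>0$ with the listed properties.
\begin{enumerate}[(i)]
\item\label{it: log} $\Omega=\R^3$, the flux $f=\nabla h$ is uniformly hyperbolic on every slab $\{|u_2|\le R\}$, the component $v_2$ is bounded, and $v_1(t,0)=-\log t$.
\item\label{it: convex} $\Omega\subset\R^N$ is bounded and convex, $f=\nabla h$ with $h\in C^\infty(\R^N)$ is genuinely nonlinear on $\Omega$, the set $v(H)$ is compact, and $|\partial_xv|\ge c/\rho$.
\item\label{it: power} $\Omega\subset\R^3$, the flux $f=\nabla h$ is genuinely nonlinear on $\Omega$ and uniformly hyperbolic on $v(H)$, and $|v|\ge c\rho^{m-1}$, where $m\in(\frac12,1)$ is given in advance.
\item\label{it: degenerate} $\Omega\subset\R^3$, the flux is real-analytic, $Df$ has the eigenvalues $-1,0,1$, the set $v(H)$ is compact, and $|\partial_xv|\ge c/\rho$.
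\end{enumerate}
\end{prop}

To cut off $v$ in space we use two classical facts on strictly hyperbolic systems in one dimension, which are always symmetrizable; see~\cite[Ch.~2]{Majda}. First, smooth $\Omega$-valued data that are constant outside a compact set have a smooth $\Omega$-valued solution for a short time. Second, two smooth solutions that agree initially on an open interval agree on each compact subinterval for a short time.

\begin{lem}
\label{lem: cutoff}
Let $f$ be strictly hyperbolic on a connected open set $\Omega$, let $v\colon H\to\Omega$ be a smooth solution and let $\bar u\in\Omega$. There are $T\in(0,1)$ and a punctured solution $u$ on $[0,T]$ such that $u(t,x)=v(T-t,-x)$ for $|x|\le1$ and $u(t,x)=\bar u$ for $|x|\ge5$. In particular, the values of $u$ on $\{|x|\ge1\}$ form a compact subset of $\Omega$.
\end{lem}

\begin{proof}
As $\Omega$ is connected, there is a smooth $w_0\colon\R\to\Omega$ with $w_0=v(0,\cdot)$ for $\frac12\le|x|\le3$ and $w_0=\bar u$ for $|x|\ge4$. Let $w$ be the smooth solution with these data. For small $T$ and $0\le t\le T$ we have $w=v$ if $1\le|x|\le2$ and $w=\bar u$ if $|x|\ge5$. Define $u(t,x)$ as $v(T-t,-x)$ for $|x|\le2$ and as $w(T-t,-x)$ for $|x|\ge1$.
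\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: amplitude}]
Apply Lemma~\ref{lem: cutoff} with $\bar u=0$ to Proposition~\ref{prop: main}~\ref{it: log}. Then $u_1(t,0)=-\log(T-t)$. The variation of $u(t,\cdot)$ dominates its supremum because its support is compact. Since $u_2$ is bounded, the convex hull of the range lies in a slab.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm: variation} and~\ref{thm: Majda}]
Apply Lemma~\ref{lem: cutoff} to items \ref{it: convex} and \ref{it: degenerate}, respectively. In both cases $u$ takes values in a compact subset of $\Omega$. We have $|\partial_xu(t,0)|\ge c/(T-t)$ for $t<T$, and
\begin{align*}
  \TV(u(t,\cdot))\ge c\int_0^1\bigl(x^2+(T-t)^2\bigr)^{-1/2}\,\d x,\qquad 0\le t\le T.
\end{align*}
The integral tends to infinity as $t\nearrow T$ and diverges for $t=T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: Lp}]
Apply Lemma~\ref{lem: cutoff} to item \ref{it: power} with $m=1-1/p$. For $|x|\le1$ we get $|u|^p\ge c^p(x^2+(T-t)^2)^{-1/2}$, so the $L^p$-norm blows up. The range of $u$ lies in the union of $v(H)$ and a compact subset of $\Omega$, where $f$ is uniformly hyperbolic. The range is closed in $\R^3$ because $|u|\to\infty$ at $(T,0)$. We can therefore multiply $h$ by a smooth function that is supported in $\Omega$ and equals $1$ near the range, and obtain $h\in C^\infty(\R^3)$.
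\end{proof}

\section{Proof of Proposition~\ref{prop: main}: a logarithmic profile}
\label{sec: log}

This section proves item \ref{it: log}. By a \emph{Jacobi matrix} we mean a real symmetric tridiagonal matrix whose entries next to the diagonal are all non-zero. An eigenvector of such a matrix is determined by its last component, as one sees by reading the rows from the bottom up. Consequently, that component is non-zero and all eigenvalues are simple.

We look for $h$ and $v$ of the form
\begin{align*}
  h(u)=u_1u_2+\beta(u_3)u_2+\alpha(u_3),\qquad v(t,x)=F(y)-(\log t)\,e_1,\qquad y=\frac xt,
\end{align*}
where $e_1=(1,0,0)$. With $a\coloneqq\alpha''$ and $b\coloneqq\beta'$ we have
\begin{align}
\label{eq: Hessian}
  D^2h(u)=\begin{pmatrix}0&1&0\\1&0&b(u_3)\\0&b(u_3)&a(u_3)+b'(u_3)u_2\end{pmatrix}.
\end{align}
This matrix does not depend on $u_1$. For $t>0$, equation \eqref{eq: PDE} therefore reduces to $(D^2h(F)-y)F'=e_1$, that is,
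\begin{align}
\label{eq: profile}
\begin{split}
  F_2'-yF_1'&=1,\\
  F_1'-yF_2'+b(F_3)F_3'&=0,\\
  b(F_3)F_2'+\bigl(a(F_3)+b'(F_3)F_2-y\bigr)F_3'&=0.
\end{split}
\end{align}
On the half-lines $\pm y\ge2$, the constant coefficients $a=0$, $b=\mp1$ admit the elementary solutions
\begin{align}
\label{eq: outer}
  F_1'=-\frac1y-\frac1{y(y^2-2)},\qquad F_2'=-\frac1{y^2-2},\qquad F_3'=\frac1{|y|(y^2-2)}.
\end{align}
They become singular when $y$ reaches an eigenvalue of the coefficient matrix. We join them smoothly across $[-2,2]$ by using $B=b(F_3)$ and $P=F_3'$ as controls.

\begin{lem}
\label{lem: gluing}
There are smooth functions $a,b\colon\R\to\R$ and a smooth solution $F\colon\R\to\R^3$ to \eqref{eq: profile} such that:
\begin{enumerate}[(a)]
\item $F(0)=0$ and \eqref{eq: outer} holds for $|y|\ge2$,
\item $a$ and $b$ are constant near $+\infty$ and near $-\infty$,
\item if $b(s)=0$, then $b'(s)=0$ and $a(s)\ne\pm1$.
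\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: The controls.} Take a smooth odd function that equals $1$ at $y=1$ and $-1$ for $y\ge2$, and let $B$ be its cube. Then $B'=0$ wherever $B=0$. Let $P$ be a smooth, even and positive function with $P(1)=1$ and $P(y)=1/(y^3-2y)$ for $y\ge2$. The product $G\coloneqq BP$ satisfies $G(\pm1)=\pm1$, and $G(y)=-1/(y^3-2y)$ for $|y|\ge2$.

\emph{Step 2: The profile.} Define $F$ by $F(0)=0$ and
\begin{align*}
  F_1'=\frac{y-G}{1-y^2},\qquad F_2'=\frac{1-yG}{1-y^2},\qquad F_3'=P.
\end{align*}
Both numerators vanish at $y=\pm1$, so $F$ is smooth. Direct substitution gives (a) and
\begin{align}
\label{eq: two rows}
  F_2'-yF_1'=1,\qquad F_1'-yF_2'+BP=0.
\end{align}

\emph{Step 3: The coefficients.} Since $P$ is positive, even and integrable, $F_3$ is a diffeomorphism from $\R$ onto a bounded interval $(-\ell,\ell)$. On this interval we define first $b$ and then $a$ by
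\begin{align}
\label{eq: a and b}
  b(F_3(y))\coloneqq B(y),\qquad a(F_3(y))\coloneqq y-\frac{B(y)F_2'(y)}{P(y)}-b'(F_3(y))F_2(y).
\end{align}
Together with \eqref{eq: two rows}, this yields \eqref{eq: profile}. For $\pm y\ge2$ we have $B=\mp1$ and $BF_2'/P=y$. Hence $b=\mp1$ and $a=0$ near $\pm\ell$, and extending by these constants gives (b). Finally, if $b(s)=0$, then $s=F_3(y)$ with $B(y)=0$, so that $y\ne\pm1$. We get $b'(s)=B'(y)/P(y)=0$, and then $a(s)=y$ by \eqref{eq: a and b}. This is (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: main}~\ref{it: log}]
Take $a$, $b$ and $F$ from Lemma~\ref{lem: gluing}, choose $\alpha,\beta$ with $\alpha''=a$ and $\beta'=b$, and define $h$ and $v$ as above. If $b(u_3)\ne0$, then \eqref{eq: Hessian} is a Jacobi matrix. If $b(u_3)=0$, then by (c) it has the three distinct eigenvalues $-1$, $1$ and $a(u_3)$. Thus, $\nabla h$ is strictly hyperbolic on $\R^3$. By (b), the matrices $D^2h(u)$ with $|u_2|\le R$ form a compact set, which gives uniform hyperbolicity on slabs.

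The function $v$ solves \eqref{eq: PDE} for $t>0$ and satisfies $v_1(t,0)=-\log t$. By \eqref{eq: outer}, on each half-line $\pm y\ge2$ the function $F'(y)+e_1/y$ is rational and of order $O(y^{-2})$. Hence $F(y)+(\log|y|)e_1=E_\pm(1/y)$ there, with $E_\pm$ smooth up to and including $0$. It follows that $v_2$ is bounded and that
\begin{align*}
  v(t,x)=E_\pm(t/x)-(\log|x|)\,e_1\qquad\text{for }\pm x\ge2t.
\end{align*}
Therefore, $v$ extends smoothly to $H$.
\end{proof}

\section{Proof of Proposition~\ref{prop: main}: complex profiles}
\label{sec: complex}

For the other items we prescribe the solution first and find the flux afterwards. We identify $\C$ with $\R^2$, and a dot always denotes the real inner product. Let $H_\delta$ be the open sector $-\delta<\theta<\pi+\delta$, with $\delta>0$ small.

\begin{defn}
\label{def: potential}
A real-analytic map $\phi\colon H_\delta\to\R^N$ is an \emph{admissible potential} if:
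\begin{enumerate}[(a)]
\item $\phi_{xx}$, $\phi_{xt}$, $\phi_{tt}$ are linearly independent at every point,
\item $v\coloneqq\phi_x$ is a local diffeomorphism onto an embedded surface $\Sigma\subset\R^N$, and $-\phi_t=f_0(v)$ for some $f_0\colon\Sigma\to\R^N$.
\end{enumerate}
It is \emph{exact} if, in addition, $-\phi_t\cdot\d v=\d(h_0(v))$ for some $h_0\colon\Sigma\to\R$.
\end{defn}

In this situation $\Sigma$ and $f_0$ are real-analytic, and $v$ solves \eqref{eq: PDE} for every extension $f$ of $f_0$. Differentiating $f(v)=-\phi_t$ shows that every such extension satisfies
\begin{align}
\label{eq: chain}
  Df(v)\,\phi_{xx}=-\phi_{xt},\qquad Df(v)\,\phi_{xt}=-\phi_{tt}.
\end{align}
By (a), the map $v$ is an immersion. To check (b), we use that an immersion which is injective on a compact set is an embedding near that set. The form $\phi_t\cdot\d v$ is closed if and only if
\begin{align}
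\label{eq: closed}
  \phi_{xx}\cdot\phi_{tt}-|\phi_{xt}|^2=0.
\end{align}
The left-hand side is the sum of the Hessian determinants of the components of $\phi$. Both (a) and \eqref{eq: closed} may thus be checked in the orthonormal polar frame. For $\mu\in\C$, the radial, mixed and angular entries of the Hessian of $\rho^\mu\Psi(\theta)$ in this frame are $\rho^{\mu-2}$ times
\begin{align}
\label{eq: polar}
  \mu(\mu-1)\Psi,\qquad(\mu-1)\Psi',\qquad\mu\Psi+\Psi''.
\end{align}

Consider $\phi=\rho^m(\Psi,|\Psi|)\in\C\times\R$, where $m\in(0,1)$ and $\Psi=\Psi(\theta)$ has no zeros. In the spirit of~\cite{AEK}, we pass to the projective variable $\Psi'/\Psi=X+\ii Y$. By \eqref{eq: polar}, condition \eqref{eq: closed} becomes the Riccati equation
\begin{align}
\label{eq: Riccati}
  mX'+X^2+m^2=\bigl(m-\tfrac12\bigr)Y^2,
\end{align}
in which $Y$ is a control. If $\Psi$ is real, or if $m\le\frac12$, then $(\arctan(X/m))'\le-1$, and no solution exists on all of $[0,\pi]$. If $m>\frac12$, we can hold $X$ at zero by letting $\Psi$ run around the unit circle at the right speed.

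\begin{lem}
\label{lem: power}
Let $m\in(\frac12,1)$ and $k\coloneqq m(m-\frac12)^{-1/2}$. For small $\delta$, the potential $\phi=\rho^m(\e^{\ii k\theta},1)$ is admissible and exact, and $|v|\ge c\rho^{m-1}$ for some $c>0$.
\end{lem}

\begin{proof}
The three vectors in \eqref{eq: polar} are
\begin{align*}
  m(m-1)(\e^{\ii k\theta},1),\qquad(m-1)(\ii k\e^{\ii k\theta},0),\qquad\bigl((m-k^2)\e^{\ii k\theta},m\bigr).
\end{align*}
They are linearly independent over $\R$ since $k\ne0$. Next,
\begin{align*}
  v&=\rho^{m-1}\bigl((m\cos\theta-\ii k\sin\theta)\e^{\ii k\theta},\,m\cos\theta\bigr),\\
  |v|&=\rho^{m-1}\bigl(2m^2\cos^2\theta+k^2\sin^2\theta\bigr)^{1/2}.
\end{align*}
The curve $\theta\mapsto v/|v|$ is an immersion because $v$ is one. It is injective on $[0,\pi]$ because its last component is strictly decreasing there. For small $\delta$, the map $v$ is therefore a diffeomorphism from $H_\delta$ onto the cone over an embedded arc, and $\phi$ is admissible. Finally, $(X,Y)=(0,k)$ solves \eqref{eq: Riccati}. Hence $\phi_t\cdot\d v$ is closed on the simply connected set $H_\delta$, and $\phi$ is exact.
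\end{proof}

For bounded solutions we replace the growth in $\rho$ by a rotation. Put
\begin{align*}
  \psi_\pm\coloneqq\rho^{1+\ii}\e^{\pm\ii\theta}=(x\pm\ii t)\rho^{\ii}.
\end{align*}

\begin{lem}
\label{lem: spiral}
For small $\delta$, the potentials $(\psi_+,\rho)\in\R^3$ and $(\psi_+,\psi_-,\rho)\in\R^5$ are admissible, and the second one is exact. In both cases $\Sigma$ is an annulus with coordinates $(\log\rho\bmod2\pi,\theta)$, the set $v(H)$ is compact, and $|\partial_xv|\ge c/\rho$ on $H$ for some $c>0$.
\end{lem}

\begin{proof}
For $(\psi_+,\rho)$, formula \eqref{eq: polar} gives the vectors $(\ii-1,0)$, $(-1,0)$ and $(\ii,1)$, up to the factor $\rho^{-1}$ and a common rotation of $\C$. They are independent, which proves (a) for both potentials. With $C=\cos\theta$ and $S=\sin\theta$ we have $\partial_x\rho=C$, $\partial_t\rho=S$ and
\begin{align*}
  \partial_x\psi_\pm=\rho^{\ii}\bigl(1\mp CS+\ii C^2\bigr),\qquad\partial_t\psi_\pm=\rho^{\ii}\bigl(\mp S^2+\ii(CS\pm1)\bigr).
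\end{align*}
Thus, $v$ and $\phi_t$ are functions of $(\log\rho\bmod2\pi,\theta)$. For $\theta\in[0,\pi]$, the last component $C$ of $v$ determines $\theta$. The first component then determines $\rho^{\ii}$, since $1-CS>0$. This proves (b) and the compactness of $v(H)$. The function $\rho|\phi_{xx}|$ is positive and depends only on $\theta$, which gives the lower bound.

The formulas above also yield
\begin{align*}
  \partial_t\psi_\pm\cdot\d(\partial_x\psi_\pm)=\pm\bigl(\d\log\rho-2CS\,\d\theta\bigr)-S^2\,\d\theta,\qquad\partial_t\rho\,\d(\partial_x\rho)=-S^2\,\d\theta.
\end{align*}
For the second potential, the terms with $\pm$ cancel. We obtain $-\phi_t\cdot\d v=3S^2\,\d\theta$ and take $h_0=\frac32(\theta-CS)$.
\end{proof}

We now construct the flux for the two exact potentials. Both satisfy
\begin{align}
\label{eq: scaling}
  \phi(\lambda t,\lambda x)=\lambda^mR(\lambda)\phi(t,x),\qquad\lambda>0,
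\end{align}
with orthogonal matrices $R(\lambda)$. In Lemma~\ref{lem: power}, $R(\lambda)$ is the identity. In Lemma~\ref{lem: spiral}, we have $m=1$ and $R(\lambda)=\diag(\lambda^{\ii},\lambda^{\ii},1)$ on $\C^2\times\R$. Recall that for a gradient flux
\begin{align*}
  r_i\cdot\nabla\lambda_i=D^3h(r_i,r_i,r_i).
\end{align*}

\begin{lem}
\label{lem: flux}
Let $\phi$ be one of the two exact potentials. There is a smooth function $h$ on a tubular neighborhood $V$ of $\Sigma$ such that $\nabla h=f_0$ on $\Sigma$ and $\nabla h$ is strictly hyperbolic and genuinely nonlinear on $V$. At the point $v(\rho,\theta)$, the eigenvalues of $D^2h$ depend only on $\theta$, and there are unit eigenvectors of the form $R(\rho)r_i(\theta)$ with smooth $r_i$.
\end{lem}

\begin{proof}
Along the arc $\rho=1$, apply the Gram--Schmidt process to $\phi_{xx},\phi_{xt},\phi_{tt}$ and complete the result to a smooth orthonormal frame $E_1,\dots,E_N$. Transport this frame by $R(\rho)$. We obtain a frame on $\Sigma$, and by \eqref{eq: scaling} its first three vectors are the Gram--Schmidt vectors at every point. In particular, $E_1,E_2$ span the tangent plane. Near $\Sigma$ we use the coordinates $u=\sigma+\sum_{j\ge3}n_jE_j(\sigma)$ with $\sigma\in\Sigma$, and we set
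\begin{align*}
  h(u)\coloneqq h_0(\sigma)+\sum_{j\ge3}n_j\,f_0(\sigma)\cdot E_j(\sigma)+\frac12\sum_{j,l\ge3}c_{jl}(\sigma)n_jn_l+\frac16\kappa(\sigma)n_N^3.
\end{align*}
The smooth functions $c_{jl}=c_{lj}$ and $\kappa$ are still to be chosen. By exactness, $\nabla h=f_0$ on $\Sigma$.

Let $J_{jl}\coloneqq E_j\cdot D^2h\,E_l$ on $\Sigma$. From \eqref{eq: chain} we obtain
\begin{align*}
  J_{21}\ne0,\qquad J_{j1}=0\quad(j\ge3),\qquad J_{32}\ne0,\qquad J_{j2}=0\quad(j\ge4).
\end{align*}
In fact, \eqref{eq: chain} determines the first two columns of $J$, and by \eqref{eq: scaling} they depend only on $\theta$. For $j,l\ge3$, the quadratic term in $h$ contributes $c_{jl}$ to $J_{jl}$. We choose it so that $J_{jl}=1$ if $|j-l|=1$ and $J_{jl}=0$ otherwise. Then $J$ is a Jacobi matrix that depends only on $\theta$, and not on $\kappa$. Its eigenvalues are simple, and the condition $r_i\cdot E_N>0$ selects smooth unit eigenvectors of the required form.

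On $\Sigma$, the cubic term in $h$ contributes $\kappa\,(r_i\cdot E_N)^3$ to $D^3h(r_i,r_i,r_i)$. A sufficiently large smooth function $\kappa$ makes $D^3h(r_i,r_i,r_i)$ positive for all $i$. Strict hyperbolicity and genuine nonlinearity are open conditions, so they persist on a tubular neighborhood.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: main}~\ref{it: power}]
Combine Lemmas~\ref{lem: power} and~\ref{lem: flux} and take $\Omega=V$. On $v(H)$, the eigenvalues of the symmetric matrix $D^2h$ are distinct continuous functions of $\theta\in[0,\pi]$. This gives uniform hyperbolicity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: main}~\ref{it: degenerate}]
Take $\phi=(\psi_+,\rho)$. By Lemma~\ref{lem: spiral}, it suffices to find an analytic extension $f$ of $f_0$ to a connected neighborhood of $\Sigma$ such that
\begin{align}
\label{eq: char}
  \det(\lambda-Df)=\lambda^3-\lambda\qquad\text{for all }\lambda.
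\end{align}
Use the analytic coordinates $u=\sigma+n\nu(\sigma)$, where $\nu$ is a unit normal field of $\Sigma$. The derivative $\partial_nf$ enters $Df$ through the matrix $\partial_nf\otimes\nabla n$, which has rank at most one. Hence, the three lower coefficients of $\det(\lambda-Df)$ are affine functions of $\partial_nf\in\R^3$, and they depend analytically on $(\sigma,n,\partial_\sigma f)$.

This affine map is invertible when $n=0$ and $\partial_\sigma f=\partial_\sigma f_0$. Indeed, by \eqref{eq: chain}, in the basis $\phi_{xx},-\phi_{xt},\phi_{tt}$ we have
\begin{align*}
  Df=\begin{pmatrix}0&0&c_1\\1&0&c_2\\0&1&c_3\end{pmatrix},\qquad\det(\lambda-Df)=\lambda^3-c_3\lambda^2-c_2\lambda-c_1.
\end{align*}
Since $\phi_{tt}$ is transversal to $\Sigma$, the last column is an invertible affine function of $\partial_nf$.

Near the Cauchy data, \eqref{eq: char} is therefore equivalent to a system $\partial_nf=\Phi(\sigma,n,\partial_\sigma f)$ with analytic $\Phi$. By the Cauchy--Kovalevskaya theorem, every point of $\Sigma$ has a neighborhood of the form $\{\sigma\in U,\ |n|<\eps\}$ on which there is an analytic solution with $f=f_0$ at $n=0$. The equation determines the Taylor series in $n$, so these local solutions agree on overlaps. Together they define $f$.
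\end{proof}

\section{Proof of Proposition~\ref{prop: main}: a convex state space}
\label{sec: convex}

Lemmas~\ref{lem: spiral} and~\ref{lem: flux} give the solution required in item \ref{it: convex} for a $5\times5$ system, but only on a neighborhood of an annulus. We fill in the hole by adding unknowns that vanish on this solution.

Let $h\in C^\infty(\R^n)$ and $K\subset\R^n$. We call $\tilde h\in C^\infty(\R^n\times\R^M)$ an \emph{enlargement} of $h$ along $K$ if $\nabla\tilde h(u,0)=(\nabla h(u),0)$ for $u\in K$. If $v$ is a $K$-valued solution for the flux $\nabla h$, then $(v,0)$ is a solution for $\nabla\tilde h$. In the next two lemmas, $Q\subset\R^n$ is compact and convex, $K\subset Q$ is compact and connected, and $\nabla h$ is strictly hyperbolic and genuinely nonlinear on $K$.

\begin{lem}
\label{lem: enlarge 1}
Suppose that $A$ is a smooth field of symmetric matrices on $\R^n$ with simple eigenvalues, and that $A=D^2h$ near $K$. Then $h$ has an enlargement along $K$ whose gradient is strictly hyperbolic on $Q\times\{0\}$ and genuinely nonlinear on $K\times\{0\}$.
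\end{lem}

\begin{proof}
\emph{Step 1: Approximating $D^2h-A$.} Expand $D^2h-A$ in a fixed basis of symmetric matrices of the form $\xi\otimes\xi$. Each coefficient $c$ vanishes near $K$. We can write $4c=(\chi+c)^2-(\chi-c)^2$, where $\chi$ is smooth, vanishes near $K$ and equals $1$ on the support of $c$. Thus, $D^2h-A$ is a finite sum of terms $\pm a^2\,\xi\otimes\xi$ with smooth functions $a$ that vanish near $K$. For each term we use Nash's spiral~\cite{Nash},
\begin{align*}
  g_{\mathrm c}\coloneqq\omega^{-1}a\cos(\omega\,\xi\cdot u),\qquad g_{\mathrm s}\coloneqq\omega^{-1}a\sin(\omega\,\xi\cdot u),
\end{align*}
for which
\begin{align*}
  \nabla g_{\mathrm c}\otimes\nabla g_{\mathrm c}+\nabla g_{\mathrm s}\otimes\nabla g_{\mathrm s}=a^2\,\xi\otimes\xi+\omega^{-2}\,\nabla a\otimes\nabla a.
\end{align*}
Taking $\omega$ large, we obtain functions $g_1,\dots,g_M$ that vanish near $K$, and signs $\epsilon_j$, such that
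\begin{align*}
  A_1\coloneqq D^2h-\sum_j\epsilon_j\nabla g_j\otimes\nabla g_j
\end{align*}
has simple eigenvalues on $Q$. Replace $g_j$ by $\sqrt j\,g_j$, and put $g\coloneqq(g_1,\dots,g_M)$ and $\Lambda\coloneqq\diag(j\epsilon_j)$. Then $A_1=D^2h-Dg^\top\Lambda^{-1}Dg$.

\emph{Step 2: Adding fast fields.} For $L>0$ define
\begin{align*}
  \tilde h(u,w)\coloneqq h(u)+L\,w\cdot g(u)+\frac{L^2}2\,w\cdot\Lambda w+\sum_jw_j^3.
\end{align*}
This is an enlargement along $K$, and
\begin{align*}
  D^2\tilde h(u,0)=\begin{pmatrix}D^2h&L\,Dg^\top\\L\,Dg&L^2\Lambda\end{pmatrix}.
\end{align*}
Let $L\to\infty$. All the following limits are uniform on $Q$. Dividing the matrix by $L^2$ shows that it has $M$ distinct eigenvalues $L^2(j\epsilon_j+o(1))$. For $\lambda$ in a bounded set, the Schur complement formula gives
\begin{align*}
  \frac{\det(D^2\tilde h(u,0)-\lambda)}{\det(L^2\Lambda-\lambda)}=\det\bigl(D^2h-\lambda-Dg^\top(\Lambda-L^{-2}\lambda)^{-1}Dg\bigr)\longrightarrow\det(A_1-\lambda).
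\end{align*}
The limit changes sign at $n$ uniformly separated points. For large $L$, this provides $n$ further distinct eigenvalues, which stay bounded. Hence, all $n+M$ eigenvalues are simple.

For $u$ near $K$ we have $g=0$. The eigenvectors at $(u,0)$ are then $(r_i,0)$ and $(0,e_j)$, and $D^3\tilde h$ takes the non-zero values $D^3h(r_i,r_i,r_i)$ and $6$ on them.
\end{proof}

\begin{lem}
\label{lem: enlarge 2}
Suppose that $\nabla h$ is strictly hyperbolic on $Q$. Then $h$ has an enlargement along $K$ whose gradient is strictly hyperbolic and genuinely nonlinear on $Q\times\{0\}$.
\end{lem}

\begin{proof}
There are smooth unit eigenvectors $r_i$ on a convex neighborhood of $Q$. Since $K$ is connected, we can orient them so that $\gamma_i\coloneqq D^3h(r_i,r_i,r_i)>0$ on $K$. The set $Q'\coloneqq\{u\in Q:\min_i\gamma_i(u)\le0\}$ is compact and disjoint from $K$. If it is empty, there is nothing to do.

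For $z\in Q'$, choose a smooth function $g_z$ that vanishes near $K$ and has $\nabla g_z(z)=\sum_ir_i(z)$. Choose also a smooth bump function $\kappa_z\ge0$ with $\kappa_z(z)>0$, supported where $r_i\cdot\nabla g_z>0$ for all $i$. Finitely many of the sets $\{\kappa_z>0\}$ cover $Q'$. Denote the corresponding functions by $g_j,\kappa_j$ with $1\le j\le M$, and fix distinct numbers $c_j<\min_Q\lambda_1$. After multiplying all $\kappa_j$ by a large constant, we have
\begin{align}
\label{eq: Gamma}
  \Gamma_i\coloneqq\gamma_i+\sum_j\kappa_j\Bigl(\frac{r_i\cdot\nabla g_j}{\lambda_i-c_j}\Bigr)^3>0\quad\text{on }Q,\qquad1\le i\le n.
\end{align}
Indeed, the sum is non-negative on $Q$ and positive on $Q'$. By compactness, \eqref{eq: Gamma} survives if we add a small positive constant to each $\kappa_j$. We may thus assume $\kappa_j>0$ everywhere. For $\eps>0$ set
\begin{align*}
  \tilde h(u,w)\coloneqq h(u)+\sum_j\Bigl(\eps\,g_j(u)w_j+\frac{c_j}2w_j^2+\frac{\kappa_j(u)}{6\eps^3}w_j^3\Bigr).
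\end{align*}
This is an enlargement along $K$.

Let $\eps\to0$. Again, all limits are uniform on $Q$. The matrix $D^2\tilde h(u,0)$ converges to $D^2h(u)\oplus\diag(c_j)$, which has simple eigenvalues. So its eigenvalues are simple for small $\eps$, and its unit eigenvectors $\zeta=(r,s)$, suitably oriented, converge to $(r_i,0)$ or $(0,e_j)$. At $(u,0)$ we have
\begin{align}
\label{eq: third}
  D^3\tilde h(\zeta,\zeta,\zeta)=D^3h(r,r,r)+3\eps\sum_js_j\,D^2g_j(r,r)+\eps^{-3}\sum_j\kappa_js_j^3.
\end{align}
If $\zeta\to(r_i,0)$ and $\lambda$ is the eigenvalue of $\zeta$, then the eigenvalue equation gives $s_j=\eps\,(r\cdot\nabla g_j)/(\lambda-c_j)$. Hence, \eqref{eq: third} converges to $\Gamma_i>0$. If $\zeta\to(0,e_j)$, then $\eps^3$ times \eqref{eq: third} converges to $\kappa_j>0$. All fields are therefore genuinely nonlinear on $Q\times\{0\}$ for small $\eps$.
\end{proof}

It remains to find the matrix field $A$. Here the presence of two spirals helps for a second time.

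\begin{proof}[Proof of Proposition~\ref{prop: main}~\ref{it: convex}]
Let $\phi=(\psi_+,\psi_-,\rho)$, take $h$ and $V$ from Lemma~\ref{lem: flux}, and put $K\coloneqq v(H)$. The set $V$ deformation retracts onto $\Sigma$, and hence onto the circle $\theta=\frac\pi2$ in $\Sigma$. The eigenvectors from Lemma~\ref{lem: flux} therefore extend to a smooth orthonormal eigenframe $O\colon V\to\mathrm O(5)$. Along that circle, $O$ is the loop
\begin{align*}
  [0,2\pi]\ni s\mapsto\diag(\e^{\ii s},\e^{\ii s},1)
\end{align*}
times a constant matrix. This loop is the product of two full rotations in a plane. It is contractible, because $\pi_1(\mathrm{SO}(5))=\mathbb Z/2\mathbb Z$. Consequently, there is a smooth homotopy $O_\tau\colon V\to\mathrm O(5)$, $\tau\in[0,1]$, from a constant map $O_0$ to $O_1=O$.

Let $\chi\in C_c^\infty(V;[0,1])$ be equal to $1$ near $K$, and define
\begin{align*}
  A(u)\coloneqq O_{\chi(u)}(u)\,\diag\bigl(\chi(u)\lambda_j(u)+(1-\chi(u))\,j\bigr)_{j=1}^5\,O_{\chi(u)}(u)^\top.
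\end{align*}
This field extends by a constant to $\R^5$. It has simple eigenvalues and agrees with $D^2(\chi h)$ near $K$. Apply Lemma~\ref{lem: enlarge 1} to $\chi h\in C^\infty(\R^5)$ and a closed ball $Q\supset K$. Then apply Lemma~\ref{lem: enlarge 2} to the result, with the sets $K\times\{0\}\subset Q\times\{0\}$.

We obtain a smooth function on some $\R^N$ whose gradient is strictly hyperbolic and genuinely nonlinear on the compact convex set $Q\times\{0\}$. The same holds on the set $\Omega$ of points at distance less than $\eps$ from $Q\times\{0\}$, if $\eps$ is small. This set is bounded, open and convex. The map $(v,0)$ solves the enlarged system, and Lemma~\ref{lem: spiral} supplies its remaining properties.
\end{proof}

\end{document}
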